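\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\R}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\tX}{\tilde X}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\GL}{GL}

\begin{document}
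\title[Lifting automorphic bundles]{Lifting automorphic bundles to the minimal compactification in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X^*$ be the minimal compactification of a Shimura variety of abelian type, reduced at an odd prime of hyperspecial level, or of a Siegel modular variety in any positive characteristic. We show that every closed Ekedahl--Oort stratum of $X^*$ has a unique fundamental class in motivic cohomology with supports, and that these classes span a subring isomorphic to the cohomology ring of the compact dual. In particular, every automorphic bundle extends canonically to $X^*$ as a virtual vector bundle with rational coefficients. For $\A_g$ this sharpens a statement of van der Geer and Looijenga about the bivariant Chow ring. We also show that the morphism to the stack of zips does not itself extend to $\A_g^*$. The bivariant statement turns out to hold over every field, whereas the one about vector bundles fails over $\CC$.
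\end{abstract}
\maketitle

\section{Introduction and statement of the main result}

Among the compactifications of the moduli space $\A_g$ of principally polarized abelian varieties, the minimal one $\A_g^*$ stands out by involving no choices. It is also very singular, and while the Hodge bundle $\EE$ extends to the toroidal compactifications, the best one can hope for on $\A_g^*$ is to extend its Chern classes $\lambda_i$. In the rational Chow ring of a toroidal compactification these generate a copy of
\[
\check\R_g=\QQ[\lambda_1,\dots,\lambda_g]\big/\big((1+\lambda_1+\dots+\lambda_g)(1-\lambda_1+\dots+(-1)^g\lambda_g)-1\big),
\]
where we divide by the homogeneous parts of the displayed element \cite{vdG,EV}. Over $\CC$, Charney and Lee \cite{CL} lifted the $\lambda_i$ to the cohomology of $\A_g^*$ in a stable range. Goresky and Pardon \cite{GP} found natural lifts with complex coefficients, and Looijenga \cite{Lo} showed that these are in general not rational. Over $p$-adic fields, Esnault and Harris \cite{EH} obtained lifts in $\ell$-adic cohomology for Shimura varieties of Hodge type.

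In characteristic $p$ the tautological classes are represented by Ekedahl--Oort strata. This is due to van der Geer and Ekedahl \cite{vdG,EvdG} for $\A_g$, and to Wedhorn and Ziegler \cite{WZ} for Hodge type, including the toroidal compactifications. The main theorem of van der Geer and Looijenga \cite{GL} makes two assertions about the minimal compactification: that the morphism from $\A_g\otimes\FF_p$ to the stack of zips extends to $\A_g^*\otimes\FF_p$, and that this embeds $\check\R_g$ in the bivariant Chow ring $A^\bullet_\QQ(\A_g^*\otimes\FF_p)$. They also outline an analogue for Hodge type.

On a singular variety a bivariant class is a weak object. It is merely an operator on Chow groups, and there is in general no natural way to attach a cohomology class to it \cite{To}. Much more is gained if the class comes from vector bundles, for it then has a realization in every rational cohomology theory with Chern classes. For a projective scheme $S$ in characteristic $p$ this is the same as lifting the class to motivic cohomology, because the Chern character gives a ring isomorphism
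\begin{equation}\label{eq:ch}
K_0(S)\otimes\QQ\;\cong\;\textstyle\bigoplus_n H^{2n}(S,\QQ(n)).
\end{equation}
We shall construct such lifts.

Put $k=\overline{\FF}_p$. Consider the integral canonical model \cite{Ki} of a Shimura variety of abelian type whose level is hyperspecial at $p$ and sufficiently small away from $p$. We assume that $p$ is odd, except in the Siegel case. Let $X$ be a connected component of its fibre over $k$, and $X^*$ the minimal compactification of $X$ \cite{MP,Wu}. Let $G$ be the adjoint group of the reduction modulo $p$ of the underlying group. There is a smooth morphism $\zeta\colon X\to\cZ$ to the stack of $G$-zips \cite{Zh,SZ}. This stack has finitely many points $w$, and we denote the closure of $w$ by $\cZ_w$. The classes $[\cZ_w]$ form a basis of $\check\R_G:=A^\bullet_\QQ(\cZ)$. This ring is isomorphic to the rational cohomology ring of the compact dual, and its image under $\zeta^*$ contains the Chern classes of all automorphic bundles \cite{Br,WZ}. We write $X_w=\zeta^{-1}\cZ_w$ for the closed Ekedahl--Oort stratum and $X_w^*$ for its closure in $X^*$.

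\begin{theorem}\label{thm:main}
\textup{(i)} Let $c$ be the codimension of $\cZ_w$. The fundamental class of $X_w$ in $H^{2c}_{X_w}(X,\QQ(c))$ has exactly one extension
\[
[X_w^*]\in H^{2c}_{X_w^*}(X^*,\QQ(c)).
\]
\textup{(ii)} The linear map
\[
\theta\colon\check\R_G\to \textstyle\bigoplus_n H^{2n}(X^*,\QQ(n))\cong K_0(X^*)\otimes\QQ,\qquad [\cZ_w]\mapsto[X_w^*],
\]
is an injective ring homomorphism that lifts $\zeta^*$. For Hodge type, its pull-back to a smooth toroidal compactification $\tX$ is induced by the extension $\tilde\zeta\colon\tX\to\cZ$ of $\zeta$.
\end{theorem}

Applying $\theta$ to Chern characters, we see that every automorphic bundle is, rationally, the restriction of a canonical virtual vector bundle on $X^*$. These lifts respect exact sequences and tensor products, and those of flat automorphic bundles are trivial. By the uniqueness in (i) they do not depend on a symplectic embedding and are compatible with the Hecke operators prime to $p$.

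\begin{corollary}\label{cor:Ag}
For all $g$ and $p$ there is a canonical element of $K_0(\A_g^*\otimes\FF_p)\otimes\QQ$ whose pull-back to a toroidal compactification is the class of $\EE$. Its Chern classes generate a copy of $\check\R_g$, both in motivic cohomology and in the bivariant Chow ring.
\end{corollary}

The next theorem shows where the limits lie. Its first part says that the first assertion of \cite{GL} cannot be maintained as it stands; what does extend is the map of underlying topological spaces. The proof of the second assertion in \cite{GL} makes use of the first. We give an independent proof of the second, which needs no hypothesis on the characteristic. The last part is a direct consequence of \cite{Lo}.

\begin{theorem}\label{thm:limits}
\textup{(i)} For $g\ge2$ the morphism to the stack of zips does not extend to $\A_g^*\otimes k$, not even after adding a level structure prime to $p$.

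\textup{(ii)} Over every field $K$, the $\lambda_i$ lift to $A^\bullet_\QQ(\A_g^*\otimes K)$ and generate a copy of $\check\R_g$ there.

\textup{(iii)} For $g\geq7$, no element of $K_0(\A_g^*\otimes\CC)\otimes\QQ$ restricts to the class of $\EE$.
\end{theorem}

In the absence of a morphism $X^*\to\cZ$ we use a correspondence $X^*\leftarrow\cD\to\cZ$. Over a boundary point, $\cD$ parametrizes the zips that degenerate to the zip of the boundary component. Such zips differ by unipotent data and by a torsor under a finite group, and rational motivic cohomology sees neither. Our category of degenerations is modelled on the category by which Charney and Lee \cite{CL} described the homotopy type of the Satake compactification; see also \cite{ChL}. That the Ekedahl--Oort strata are well positioned at the boundary goes back to Boxer \cite{Bo} and Lan and Stroh \cite{LS}, and is also the guiding observation of \cite{GL}.

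\begin{remark}
We do not treat Shimura varieties that are not of abelian type. At large primes these carry zips \cite{MY}, and Section~2 applies to any adjoint group, but we have not established the boundary behaviour that it requires. We exclude $p=2$ outside the Siegel case only because some of our references do.
\end{remark}

\section{Descent by means of zips}

\subsection{Review of motivic cohomology}
For a separated scheme $S$ of finite type over $k$, let $C(S)$ be the graded $E_\infty$-algebra with $R\Gamma(S,\QQ(n))$ in weight $n$, computed in the category of Beilinson motives \cite{CD}. We use the six operations on that category. The functor $C$ is homotopy invariant and has descent for $h$-hypercoverings, in particular for \'etale and for proper ones \cite[Thm.\ 14.3.4]{CD}. It is unchanged by universal homeomorphisms and takes a quotient by a finite group to the invariants. The right hand side of \eqref{eq:ch} is $KH_0(S)\otimes\QQ$ by \cite[\S14.2]{CD} and \cite{Ci}, and in characteristic $p$ this equals $K_0(S)\otimes\QQ$ \cite{We}.

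If $S$ is smooth and $Z\subset S$ is closed of codimension $\ge c$, the comparison with higher Chow groups gives
\begin{equation}\label{eq:purity}
H^i_Z(S,\QQ(c))=0\quad(i\neq2c),\qquad H^{2c}_Z(S,\QQ(c))=\textstyle\bigoplus_{Z'}\QQ\,[Z'],
\end{equation}
where $Z'$ runs over the components of $Z$ of codimension $c$.

For a stack $\cX$ we let $C(\cX)$ be the homotopy limit of the $C(S)$ over all $S\to\cX$. This has smooth descent, so \eqref{eq:purity} provides fundamental classes with supports on smooth stacks. For a smooth quotient stack, $H^{2n}(\cX,\QQ(n))=A^n_\QQ(\cX)$ \cite[Thm.\ 2.2.10]{RS}.

Call a morphism of stacks \emph{acyclic} if every base change of it induces an equivalence on $C$. This property is stable under composition and can be checked on a smooth cover of the target. Affine spaces are acyclic over $k$. By descent, so are the classifying stacks of smooth connected unipotent groups and, our coefficients being rational, of finite groups.

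\subsection{The Artin stack of zips}
In this section $G$ is any adjoint group over $\FF_p$, with a Borel pair $T\subset B$ over $\FF_p$, and $\mu$ is a cocharacter of $T_k$ that pairs nonpositively with the roots of $B$.

Let $Q$ be a smooth connected affine group over $\FF_p$ endowed with a cocharacter $\mu$ over $k$. Let $M$ be the centralizer of $\mu$ and $P_\pm=M\ltimes U_\pm$ the subgroups of weights $\ge0$ and $\le0$. Write $a\mapsto\bar a$ for the projections to $M$ and $M^{(p)}$, and $\varphi$ for Frobenius. As in \cite{PWZ}, put
\[
E_Q=\{(a,b)\in P_+\times P_-^{(p)}:\varphi(\bar a)=\bar b\},\qquad \cZ(Q)=[E_Q\backslash Q_k],
\]
where $(a,b)$ acts by $\gamma\mapsto a\gamma b^{-1}$. A point of $\cZ(Q)$ is a \emph{$Q$-zip}. It consists of a $Q$-torsor, a reduction to $P_+$ whose sections we call \emph{frames}, and for every frame $e$ a \emph{matrix} $\gamma(e)\in Q/U_-^{(p)}$, subject to $\gamma(ea)=a^{-1}\gamma(e)\varphi(\bar a)$. Zips can be pushed out along homomorphisms that respect $\mu$. We put $\cZ=\cZ(G)$.

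If $Q\subset G$ contains $B$, it contains the subgroups $U_-$ and $U_-^{(p)}$ of $G$. A $Q$-zip is then the same as a $G$-zip together with a \emph{$Q$-subzip}, that is, a reduction of its torsor to $Q$ which locally contains a frame with matrix in $Q$.

\subsection{Degenerations of zips}
A \emph{type} $t$ consists of a parabolic subgroup $Q_t\supset B$ over $\FF_p$, with Levi subgroup $L_t\supset T$, and a direct factor $G_t$ of $L_t^{\rm ad}$ over $\FF_p$, such that $\mu$ is trivial in the complementary factor. Let $N_t$ be the kernel of $Q_t\to G_t$. Since $G$ is adjoint, the centre of $L_t$ is a torus, so $N_t$ is smooth and connected.

\begin{lemma}\label{lem:acyclic}
The morphism $\cZ(Q_t)\to\cZ(G_t)$ is acyclic, and its fibre over a $k$-point has just one isomorphism class of $k$-points.
\end{lemma}

\begin{proof}
Write $Q=Q_t=U\rtimes L$ and factor the morphism as
\[
[E_Q\backslash Q]\to[E_Q\backslash L]\to[E_L\backslash L]\to[E_{G_t}\backslash G_t].
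\]
After base change to $L$, the first arrow has fibre the affine space $U$, and the second has fibre the classifying stack of the smooth connected unipotent group $E_U$. So both are acyclic.

Let $A=\ker(L\to G_t)$, a connected reductive group that commutes with $\mu$. The base change of the third arrow to $G_t$ is $[A\backslash L]$, where $a$ acts by $l\mapsto al\varphi(a)^{-1}$. Let $L'$ be the kernel of the map from $L$ to the complementary factor of $L^{\rm ad}$. It commutes with $A$, and $L'\to G_t$ is smooth and surjective. After the further base change to $L'$ we get $[A\backslash A]\times L'$. By Lang's theorem $[A\backslash A]$ is the classifying stack of the finite group $A(\FF_p)$. This proves acyclicity.

For the second assertion it remains to see that $E_U$ acts transitively on each coset $Ul$. No root of $U$ is positive on $\mu$, because its opposite would be a root of $U_-\subset Q$. Thus $U$ lies in $P_-$, and hence in $P_-^{(p)}$. In particular $\dim E_U=\dim U$. The stabilizer of $\gamma\in Ul$ is the group of $a\in U\cap M$ with $\varphi(a)=\overline{\gamma^{-1}a\gamma}$. Take the usual filtration of $U$, whose quotients are vector groups with a linear action of $Q$. On each quotient the equation takes the form $x_j^p=\ell_j(x)$ for all coordinates $x_j$ of $a$, with $\ell_j$ linear, and so has finitely many solutions. Hence all stabilizers are finite, all orbits in $Ul$ are open, and there is only one.
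\end{proof}

Write $s\le t$ if $N_s\subset N_t$. The least type is $o$, with $Q_o=G_o=G$. If $s\le t$, then a root of $G_t$ is a root of $G_s$, as neither it nor its opposite occurs in $N_s$. So the parabolic subgroup $Q_{st}=(Q_s\cap Q_t)/N_s$ of $G_s$ maps onto $G_t$. This map is smooth and surjective, and so is the induced map on the subgroups $P_+$.

A \emph{degeneration} of a $G_s$-zip $\cJ$ to a $G_t$-zip $\cJ'$ over the same base is a $Q_{st}$-subzip of $\cJ$ together with an isomorphism of its push-out to $G_t$ with $\cJ'$. We write $\cJ\rightsquigarrow\cJ'$.

Degenerations $\cJ\rightsquigarrow\cJ'\rightsquigarrow\cJ''$ of types $r\le s\le t$ can be composed. The preimage of the second subzip in the first is a reduction of $\cJ$ to $(Q_r\cap Q_s\cap Q_t)/N_r$. It is a subzip, because frames lift locally along $Q_{rs}\to G_s$. Its push-out to $G_t$ is $\cJ''$, and we extend its structure group to $Q_{rt}$. Composition is associative, since both ways of composing three degenerations are induced by the same iterated preimage.

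\subsection{Descent along a proper map}
Let $q\colon\tX\to X^*$ be a surjection of connected projective $k$-schemes with $\tX$ smooth, and let $\tilde\zeta\colon\tX\to\cZ$ be a $G$-zip. Consider the category of smooth connected varieties $Y$ over $X^*$ whose structure map can be lifted to $\tX$. No lift is part of the data. A \emph{stratified zip} on $X^*$ assigns
\begin{itemize}
\item to every such $Y$ a type $t$ and a $G_t$-zip $\cJ_Y$ on $Y$,
\item to every $X^*$-morphism $u\colon Y'\to Y$ a degeneration $d_u\colon u^*\cJ_Y\rightsquigarrow\cJ_{Y'}$,
\end{itemize}
compatibly with identities and composition. It \emph{extends} $\tilde\zeta$ if $\cJ_{\tX}$ has type $o$ and is the given zip. We treat disconnected $Y$ component by component.

\begin{theorem}\label{thm:descent}
Suppose that $\tilde\zeta$ extends to a stratified zip on $X^*$. Then for every closed $\Omega\subset\cZ$, the set $\tilde\zeta^{-1}\Omega$ is the preimage of a closed subset $\Omega^*\subset X^*$, and there are maps
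\[
\theta_\Omega\colon H^i_\Omega(\cZ,\QQ(n))\to H^i_{\Omega^*}(X^*,\QQ(n))\qquad\text{with}\quad q^*\theta_\Omega=\tilde\zeta^*.
\]
They are compatible with enlarging $\Omega$, and $\theta_\cZ$ is a ring homomorphism.
\end{theorem}

\begin{proof}
For $u\colon Y'\to Y$, let $\cD_u$ be the stack whose $S$-points consist of a map $y\colon S\to Y'$, a $G$-zip on $S$, and a degeneration of that zip to $y^*u^*\cJ_Y$. If $\cJ_Y$ has type $t$, then
\[
\cD_u=Y'\times_{\cZ(G_t)}\cZ(Q_t).
\]
So $\cD_u\to Y'$ is acyclic by Lemma~\ref{lem:acyclic}. There is also a forgetful map $\cD_u\to\cZ$.

By the same lemma, for $y\in Y(k)$ there is up to isomorphism just one $G$-zip $\epsilon_Y(y)$ that degenerates to the fibre of $\cJ_Y$ at $y$. Composition with $d_u$ shows that $\epsilon_Y\circ u=\epsilon_{Y'}$. Taking for $Y'$ a point, we see that $\epsilon_Y(y)$ depends only on the image of $y$ in $X^*$. Hence $\Omega^*=q(\tilde\zeta^{-1}\Omega)$ has the stated property, and $\Omega$ and $\Omega^*$ have the same preimage in every $\cD_u$.

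By de Jong's theorem \cite{dJ} there is a proper hypercovering $Y_\bullet\to X^*$ by smooth varieties with $Y_0=\tX$. View it as a diagram indexed by $\mathsf J=\Delta^{\rm op}$. Let $\mathsf T$ be the twisted arrow category of $\mathsf J$. Its objects are the arrows $u\colon i\to j$ of $\mathsf J$, and a morphism from $u$ to $u'\colon i'\to j'$ is a factorization $u=bu'a$. Such a factorization defines
\[
\cD_u\to\cD_{u'},\qquad (y,d)\mapsto\big(ay,\ (u'ay)^*d_b\circ d\big),
\]
leaving the $G$-zip unchanged. This makes $u\mapsto\cD_u$ a functor from $\mathsf T$ to stacks over $X^*\times\cZ$. There are no higher compatibilities to check, because the degenerations between two given zips form a set.

The functor $\mathsf T\to\mathsf J$, $(i\to j)\mapsto i$, is cofinal. Indeed, for $m\in\mathsf J$ the category of diagrams $m\to i\to j$ deformation retracts onto the subcategory where $m\to i$ is the identity, and this has a final object. We thus obtain maps of graded algebras
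\[
C(\cZ)\longrightarrow\operatorname*{holim}_{u\in\mathsf T^{\rm op}}C(\cD_u)\xleftarrow{\ \sim\ }\operatorname*{holim}_{(i\to j)\in\mathsf T^{\rm op}}C(Y_i)\xleftarrow{\ \sim\ }C(X^*).
\]
The first equivalence holds by acyclicity, the second by cofinality and proper descent. This defines $\theta_\cZ$. The diagram restricts to one for $\cZ\smallsetminus\Omega$ and $X^*\smallsetminus\Omega^*$, and passing to homotopy fibres gives $\theta_\Omega$. Finally, if $u$ is the identity of $Y_0$, then $\cD_u=\tX$ and its map to $\cZ$ is $\tilde\zeta$. Hence $q^*\theta_\Omega=\tilde\zeta^*$.
\end{proof}

\section{The case of Hodge type}

\subsection{Review of the situation at the boundary}
Until the proof of Theorem~\ref{thm:main} we assume that $X$ is of Hodge type. We choose a Siegel embedding, with a principal polarization and full level $n\ge3$ prime to $p$, for which the reduction $G^\sharp$ of the group is a closed subgroup of ${\rm GSp}(\Lambda)$. Here $\Lambda$ is a symplectic $\FF_p$-space of dimension $2g$. The adjoint group of $G^\sharp$ is $G$, and we mark preimages in $G^\sharp$ by $\sharp$. Passing from $G^\sharp$ to $G$ changes neither the points nor the rational Chow ring of the stack of zips \cite{WZ}. The cocharacter $\mu$ comes from $T^\sharp$ and has weight spaces $\Lambda^1,\Lambda^0$ in $\Lambda_k$.

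Let $q\colon\tX\to X^*$ be a smooth projective toroidal compactification that maps to one of Faltings--Chai type, and let $\cG$ be the resulting semi-abelian scheme on $\tX$. We use the following facts.

\smallskip
(a) (\cite[Thms.\ 1--3 and \S5]{MP}.) The boundary of $\tX$ is a divisor with normal crossings, which we may take to be strict. It stratifies $\tX$ by smooth connected strata, which lift to smooth strata over the Witt vectors. The fibres of $q$ are connected, and a power of $\det\EE$ descends to an ample line bundle on $X^*$. The scheme $X^*$ has a finite stratification whose members are, up to universal homeomorphism, quotients of smooth connected varieties by finite groups. Every stratum of $\tX$ maps onto one of them.

\smallskip
(b) (\cite[IV.6, V.2]{FC}.) The level structure extends to an embedding of $\cG[n]$ in $(\ZZ/n)^{2g}$. At a field-valued point $x$, the abelian part $A_x$ of $\cG_x$ is principally polarized, and $A_x[n]$ is thereby identified with a subquotient of $(\ZZ/n)^{2g}$. These data depend only on $q(x)$, up to an isomorphism that is unique because $n\ge3$.

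\smallskip
(c) (\cite[\S4.3]{MP}, \cite[Thm.\ 6.2.1]{GK}.) The logarithmic de Rham bundle $\cH$ on $\tX$ is symplectic and contains $\EE$ as a Lagrangian subbundle, so that $\cH/\EE=\Lie\cG$. It carries horizontal operators $F$ and $V$ and a horizontal $G^\sharp$-structure, the latter defined over the Witt vectors. These make up a $G^\sharp$-zip. Its frames are the trivializations that take $\Lambda^1$ to $\EE$. The matrix is given by $F$ on $(\Lambda^0)^{(p)}$ and, modulo the image of $F$, by $V^{-1}$ on $(\Lambda^1)^{(p)}$. The push-out of this zip to $G$ is $\tilde\zeta$.

\smallskip
(d) (\cite[III.9, VI.1]{FC}, \cite[\S1.3]{MP}.) Let $R$ be a complete noetherian local $k$-algebra, possibly a field, with a map $\operatorname{Spec}R\to\tX$. Let $\cT_R$ and $A_R$ be the torus and the abelian part of the Raynaud extension of $\cG_R$. Let $\DD(\cG_R)$ be the value on $R$ of the contravariant Dieudonn\'e crystal of the finite part of $\cG_R[p^\infty]$. There is a surjection
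\[
\rho_R\colon\cH_R\to\DD(\cG_R),
\]
compatible with $F$, $V$ and the Hodge filtrations. Its kernel $I_R$ is isotropic, satisfies $F(I_R^{(p)})=I_R$, and projects isomorphically onto $\Lie\cT_R\subset\Lie\cG_R$. The map $\rho_R$ identifies $I_R^\perp/I_R$ with $H^1_{\rm dR}(A_R)$ and its symplectic form.

These maps are compatible with all homomorphisms $R\to R'$, local or not. To see this, reduce to the case where both rings are completed local rings at points of the toroidal Siegel variety. Their fraction fields map to the interior, and there $\rho$ is induced by the inclusion of the finite part in the $p$-divisible group of the abelian variety.

\smallskip
(e) (\cite[\S3.1]{An}.) For $x\in\tX(k)$, some trivialization of the $G^\sharp$-structure takes $I_x\subset I_x^\perp\subset\cH_x$ to the filtration of $\Lambda_k$ defined by a cocharacter of $G^\sharp$ over $\FF_p$. This is the reduction of the weight cocharacter of the boundary component. Indeed, the statement holds in characteristic zero by Hodge theory, and it is a closed condition on a stratum that is flat over the Witt vectors.

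\subsection{Construction of a stratified zip}
Conjugate the cocharacters in (e) so that they become dominant cocharacters $\nu_t$ of $T^\sharp$. They define finitely many isotropic subspaces $I_t\subset\Lambda$, which we call \emph{standard}. The stabilizer $Q_t^\sharp$ of $I_t$ is the parabolic subgroup defined by $\nu_t$. So the orbit of $I_t$ is closed in the Grassmannian, and $I_t$ is its only point fixed by $B^\sharp$.

\begin{lemma}\label{lem:position}
Let $I_1\subset\dots\subset I_m$ be conjugates of standard subspaces, and let $E$ be a conjugate of $\Lambda^1$ with $E\cap I_m=0$. Then some element of $G^\sharp(k)$ takes every $I_j$ to a standard subspace and $E$ to $\Lambda^1$.
\end{lemma}

\begin{proof}
For $i<j$, the unipotent radical of the stabilizer of $I_i$ acts trivially on $I_i^\perp/I_i$, and so stabilizes $I_j$. Hence the two stabilizers contain a common Borel subgroup. As the building is a flag complex, all $m$ of them do. So we may assume that the $I_j$ are standard.

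Let $Q$ be their common stabilizer. Choose a maximal torus of $Q$ that stabilizes $E$, and in it the conjugate $\mu'$ of $\mu$ with $E$ as its weight $1$ space. Then $I_m$ has weight $0$, so $U_-(\mu')$ fixes it pointwise and lies in $Q$. Therefore the $Q$-orbit of $E$ is open in the flag variety. The same is true of the $Q$-orbit of $\Lambda^1$, and so the two coincide.
\end{proof}

By (d) we have $I_x\cap\EE_x=0$. So the lemma shows that $I_t\cap\Lambda^1=0$, whence $I_t\subset\Lambda^0$. Let $G_t$ be the product of the simple factors of $L_t^{\rm ad}$ whose root groups act trivially on $I_t$. Let $\bar L_t$ be the image of $Q_t^\sharp$ in $\GL(I_t^\perp/I_t)$, a reductive group.

\begin{lemma}\label{lem:types}
The pair $(Q_t,G_t)$ is a type, and $Q_t^\sharp\to G_t$ factors through $\bar L_t$. If $I_s\subset I_t$, then $s\le t$.
\end{lemma}

\begin{proof}
If a root group of $L_t$ acts nontrivially on $I_t$, then two weights of $I_t$ differ by a nonzero multiple of the root. That root is then orthogonal to every cocharacter that acts on $I_t$ by scalars. Applied to $\mu$, this shows that we have a type.

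The root groups of $G_t$ act trivially on $I_t$, and by duality on $\Lambda/I_t^\perp$. So they commute with the kernel of $L_t^\sharp\to\bar L_t$. This kernel therefore has central, hence trivial, image in $G_t$.

Now let $I_s\subset I_t$. If $\alpha$ is a root of $G_t$, then the root groups of $\pm\alpha$ act trivially on $I_s$, so $\alpha$ is a root of $G_s$. A root of $N_s$ is either positive or a root of $L_s$ acting nontrivially on $I_s$, and in the latter case it is orthogonal to $\nu_t$. Either way it is a root of $Q_t$. These two observations give $N_s\subset N_t$.
\end{proof}

Let $Y$ be smooth and connected and $f\colon Y\to\tX$ a morphism. The maximal torus of the generic fibre of $f^*\cG$ extends to a closed subtorus $\cT_f\subset f^*\cG$ \cite[I.2.9]{FC}. The quotient $\cB_f$ is semi-abelian, and is abelian over a dense open subset $Y^\circ$. Since $F$ embeds $(\Lie\cG)^{(p)}$ in $\cH$ as a subbundle, we can define vector bundles
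\[
I_f=F\big((\Lie\cT_f)^{(p)}\big)\subset f^*\cH,\qquad \cH_f=I_f^\perp/I_f .
\]
By (d), the fibre $I_f(y)$ is contained in $I_{f(y)}$, with equality on $Y^\circ$. So $I_f$ is isotropic, meets $\EE$ trivially in every fibre and satisfies $F(I_f^{(p)})=I_f$. By (e), and because the orbits are closed, all its fibres are conjugate to a single standard subspace $I_s$.

If $u\colon Y'\to Y$ is a morphism with $Y'$ smooth and connected, then $u^*I_f\subset I_{fu}$. Let $I_t$ be the standard subspace for $fu$. By Lemma~\ref{lem:position}, and since $Y'$ is reduced, there is \'etale locally a frame that takes $I_s\subset I_t$ to $u^*I_f\subset I_{fu}$. Its matrix is given by $F$ on $I_t^{(p)}\subset(\Lambda^0)^{(p)}$, and so preserves both $I_s$ and $I_t$. The trivializations adapted to the two subbundles therefore form a $(Q_s^\sharp\cap Q_t^\sharp)$-subzip.

Taking for $u$ the identity, we get a $Q_s^\sharp$-subzip on $Y$. We denote its push-out to $G_s$ by $\cJ_f$. For general $u$ we get a degeneration $d_{f,u}\colon u^*\cJ_f\rightsquigarrow\cJ_{fu}$. These are compatible with composition, as one sees in a trivialization adapted to three nested subspaces, which exists by Lemma~\ref{lem:position}.

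\begin{proposition}\label{prop:independent}
Up to canonical isomorphism, $\cJ_f$ and $d_{f,u}$ depend on $f$ only through $qf$. They therefore define a stratified zip on $X^*$ that extends $\tilde\zeta$.
\end{proposition}

\begin{proof}
Suppose that $qf_1=qf_2$. By (b), the generic fibres of $\cB_{f_1}$ and $\cB_{f_2}$ are canonically isomorphic. The isomorphism extends over $Y$ by \cite[I.2.7]{FC}, and we write $\cB$ for both. On the abelian parts of the fibres it respects the polarizations and the level structures, since these are induced from the generic fibre. So it is there the canonical isomorphism of (b). By (d), the generic fibres of $\cH_{f_1}$ and $\cH_{f_2}$ are both identified with the de Rham cohomology of the generic fibre of $\cB$, with its form, its Hodge subspace, $F$ and $V$. We proceed in three steps.

\emph{The bundles agree.} Let $f$ be $f_1$ or $f_2$, let $R$ be the completed local ring of $Y$ at a $k$-point, and let $K$ be its fraction field. The module $\DD(\cB_R)$ is the kernel of $\DD(\cG_R)\to\DD(\cT_{f,R})$. Its preimage under $\rho_R$ is a direct summand of $\cH_R$ with generic fibre $I_K^\perp$, and so equals $I_{f,R}^\perp$. We thus have a surjection
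\begin{equation}\label{eq:rho}
\cH_{f,R}\to\DD(\cB_R)\quad\text{with kernel}\quad I_R/I_{f,R}.
\end{equation}
The quotient of $\cH_{f,R}$ by its Hodge subbundle is $\Lie\cB_R$, and the kernel of \eqref{eq:rho} embeds in it as the direct summand $\Lie\cT_R/\Lie\cT_{f,R}$. So
\[
\cH_{f,R}\to\DD(\cB_R)\oplus\Lie\cB_R
\]
is a split injection. After tensoring with $K$, the source is $H^1_{\rm dR}(\cB_K)$ and the map is defined in terms of $\cB_R$ and the polarization alone. Thus $\cH_{f,R}$ is the preimage of a lattice that does not depend on $f$. We conclude that $\cH_{f_1}=\cH_{f_2}$.

\emph{The subquotients agree.} For $u\colon Y'\to Y$, the bundle $\cH_{fu}$ is a subquotient of $u^*\cH_f$. To see that this presentation does not depend on $f$, it is enough to look at a general $k$-point of $Y'$, with image $y\in Y$. There $I_{fu}/u^*I_f$ is the kernel of the fibre $\cH_f(y)\to\DD(\cB_y)$ of \eqref{eq:rho}. The same map identifies the subquotient with the de Rham cohomology of the abelian part of $\cB_y$. By the first paragraph none of this depends on $f$.

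\emph{The group structures agree.} If $f$ has standard subspace $I_s$, then $\cH_f$ has an $\bar L_s$-structure. Suppose first that $Y$ is a complete curve and that $qf$ is constant. Then $Y^\circ=Y$, and comparison with a constant map shows that $\cH_f$ is canonically a constant bundle. Its $\bar L_s$-structure is then a morphism from $Y$ to $\GL(I_s^\perp/I_s)/\bar L_s$. This quotient is affine because $\bar L_s$ is reductive \cite{Ri}, so the morphism is constant.

Any two $k$-points $x_1,x_2$ in a fibre of $q$ are joined by a chain of such curves. Hence they have the same standard subspace $I_s$, and the canonical isomorphism $I_{x_1}^\perp/I_{x_1}\cong I_{x_2}^\perp/I_{x_2}$ respects the $\bar L_s$-structures. For general $Y$ it follows that the $\bar L_s$-structures of $\cH_{f_1}$ and $\cH_{f_2}$ agree at the $k$-points of $Y^\circ$, and hence everywhere.

To finish, observe that an $\bar L_s$-zip is determined by its $\bar L_s$-structure, its Hodge subbundle, $F$ and $V$. By Lemma~\ref{lem:types}, $\cJ_f$ is a push-out of that zip. The degeneration $d_{f,u}$ is induced by those trivializations of the $\bar L_s$-structure that take $I_t/I_s$ to $I_{fu}/u^*I_f$, and by their effect on the subquotient. So neither depends on $f$. When $f$ is the identity of $\tX$ we have $I_f=0$, and $\cJ_f$ is the zip $\tilde\zeta$.
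\end{proof}

\subsection{Extension of the strata across the minimal compactification}
Andreatta \cite{An} proved that $\tilde\zeta$ is smooth. We need this on each stratum and include the argument.

\begin{lemma}\label{lem:smooth}
The restriction of $\tilde\zeta$ to every stratum of $\tX$ is smooth.
\end{lemma}

\begin{proof}
The logarithmic Kodaira--Spencer map goes from the logarithmic tangent bundle to the bundle associated with $\Lie G/\Lie P_+$. Over the Witt vectors, it is an isomorphism on the generic fibre \cite{Mu} and on the interior, by the description of the completed local rings in \cite{Ki}. So it is an isomorphism outside codimension $2$, and hence everywhere.

Every first order deformation of a zip can be obtained by moving the reduction to $P_+$ while keeping the other data fixed. A logarithmic vector field $\xi$ near a point $x$ is tangent to the stratum of $x$. The connection along $\xi$ trivializes the deformation of $\cH_x$ in the direction $\xi(x)$. It keeps the $G^\sharp$-structure, $F$ and $V$ fixed, and moves $\EE_x$ by the Kodaira--Spencer image of $\xi$. Thus all first order deformations of $\tilde\zeta(x)$ occur along the stratum. As the stratum and $\cZ$ are smooth, this suffices.
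\end{proof}

\begin{lemma}\label{lem:unique}
Let $Z\subset X^*$ be a closed subset such that $q^{-1}Z$ has codimension $\ge c$ in every stratum of $\tX$. Then the restriction map
\[
H^{2c}_Z(X^*,\QQ(c))\to H^{2c}_{Z\cap X}(X,\QQ(c))
\]
is injective.
\end{lemma}

\begin{proof}
For $S$ proper over $X^*$, write $h^i(S)$ for $H^{2c+i}(S,\QQ(c))$ with supports in the preimage of $Z$. For $S_1\subset S$ closed, write $h^i(S,S_1)$ for the relative group. By \eqref{eq:purity}, $h^i$ vanishes for $i<0$ on the closure of a stratum of $\tX$. By Mayer--Vietoris the same holds on any union of such closures. Also by \eqref{eq:purity}, $h^0(\tX)$ injects into $H^{2c}_{Z\cap X}(X,\QQ(c))$. So we must show that a class $\alpha\in h^0(X^*)$ with $q^*\alpha=0$ is zero.

Filter $X^*$ by closed subsets $\emptyset=X_0\subset X_1\subset\cdots$ such that each $S=X_m\smallsetminus X_{m-1}$ is a stratum. Suppose that $\alpha$ vanishes on $X_{m-1}$. Then its restriction to $X_m$ comes from some $\beta\in h^0(X_m,X_{m-1})$. Choose a stratum of $\tX$ that maps onto $S$. Let $D$ be its closure and put $D_1=D\cap q^{-1}X_{m-1}$, a union of closed strata. Since $h^{-1}(D_1)=0$ and $\alpha$ vanishes on $D$, the image of $\beta$ in $h^0(D,D_1)$ is zero.

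It is now enough to show that the map of motives $\QQ_S\to q_*\QQ_{D\smallsetminus D_1}$ on $S$ has a left inverse. For then $h^0(X_m,X_{m-1})\to h^0(D,D_1)$ is injective, so $\beta=0$, and we conclude by induction on $m$.

By (a) there is a finite surjection $\pi\colon S'\to S$, with $S'$ smooth and connected, such that $\QQ_S\to\pi_*\QQ_{S'}$ has a left inverse. Choose a smooth connected $D'$ that is projective over $(D\smallsetminus D_1)\times_SS'$ and for which $\psi\colon D'\to S'$ is surjective, of relative dimension $e$ say. Multiplication by the $e$th power of a relatively ample class, followed by the Gysin map, gives a map $\psi_*\QQ_{D'}\to\QQ_{S'}$. Its composite with $\QQ_{S'}\to\psi_*\QQ_{D'}$ is multiplication by a positive integer. So $\QQ_S\to(\pi\psi)_*\QQ_{D'}$ has a left inverse, and this map factors through $q_*\QQ_{D\smallsetminus D_1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
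First let $X$ be of Hodge type. By Proposition~\ref{prop:independent} we may apply Theorem~\ref{thm:descent}. By Lemma~\ref{lem:smooth}, $\tilde\zeta^{-1}\cZ_w$ has pure codimension $c$ in $\tX$ and in every stratum that it meets. It is therefore the closure of $X_w$, and the subset of $X^*$ that Theorem~\ref{thm:descent} attaches to $\cZ_w$ is $X_w^*$. The image under $\theta_{\cZ_w}$ of the fundamental class of $\cZ_w$ restricts to the fundamental class of $X_w$, because $\zeta$ is smooth. By Lemma~\ref{lem:unique} it is the only such extension. This proves (i).

It also shows that $\theta$ is the map $\theta_\cZ$. So $\theta$ is a ring homomorphism with $q^*\theta=\tilde\zeta^*$. Injectivity follows as in \cite{WZ}. The ring $\check\R_G$ has Poincar\'e duality in degree $d=\dim X$, so every nonzero graded ideal contains its part of degree $d$. But $\lambda_1^d$ has positive degree on $\tX$ by (a). Hence $\tilde\zeta^*$, and with it $\theta$, is injective.

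Next suppose that a finite group $\Gamma$ acts on $X^*$ and preserves $X$ and every $X_w$. By the uniqueness in (i), the classes $[X_w^*]$ are $\Gamma$-invariant. The motivic cohomology of $X^*/\Gamma$, with or without supports, is the invariant part of that of $X^*$. So the classes $[X_w^*]$ descend uniquely to $X^*/\Gamma$, and $\theta$ descends to an injective ring homomorphism. The same holds for any scheme related to $X^*/\Gamma$ by a universal homeomorphism.

For abelian type, a component of the integral canonical model is by construction the quotient of a component of Hodge type, with the same adjoint group, by a free action of a finite group \cite[\S3.4]{Ki}. Its minimal compactification is the corresponding quotient \cite[\S5]{Wu}, and its $G$-zip is obtained by descent \cite{SZ}. Forming the quotient commutes with reduction modulo $p$ up to a universal homeomorphism. So the previous paragraph gives the theorem.
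\end{proof}

\section{The case $\A_g$}

\subsection{The virtual Hodge bundle}
In this subsection and the next, $X$ is a component of the Siegel variety over $k$ with full level $n\ge3$ prime to $p$.

\begin{proof}[Proof of Corollary~\ref{cor:Ag}]
Up to universal homeomorphism, $\A_g^*\otimes k$ is the quotient of $X^*$ by ${\rm Sp}_{2g}(\ZZ/n)$, so $\theta$ descends to it. The Ekedahl--Oort strata of $\A_g$ are defined over $\FF_p$. By uniqueness their classes are Galois invariant, and so come from $\A_g^*\otimes\FF_p$. The element we want corresponds under \eqref{eq:ch} to $\theta(\ch\EE)$. Its Chern classes are the $\theta(\lambda_i)$, and these generate $\theta(\check\R_g)$. The Chern character of vector bundles maps this ring to the bivariant Chow ring. It does so injectively, as we see by pulling back to $\tX$.
\end{proof}

\subsection{The zip does not extend}
\begin{proof}[Proof of Theorem~\ref{thm:limits}\,\textup{(i)}]
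An extension of the morphism would give an extension of the pair $(\EE,\,V\colon\EE\to\EE^{(p)})$ from $X$ to $X^*$. Suppose that we have one. The zero locus of $\det V$ has pure codimension $1$, whereas the boundary has codimension $g\ge2$. So this zero locus is the closure of the non-ordinary locus of $X$.

Let $x$ be a cusp of dimension zero. Along $q^{-1}(x)$ the group $\cG$ is a torus, so $V$ is invertible there. As $q$ is proper, $x$ has a neighbourhood $O$ such that $V$ is invertible both on $O$, for the supposed extension, and on $q^{-1}O$, for the Hodge bundle of $\cG$. On each of these, the solutions of $V(e)=e^{(p)}$ form an \'etale local system of $\FF_p$-vector spaces. The two agree on $O\cap X$. Since $\tX$ is normal, the second is the pull-back of the first, and hence is constant on $q^{-1}(x)$.

But on $q^{-1}(x)$ this local system is the character group of the torus modulo $p$. By \cite[IV.5--6]{FC}, $q^{-1}(x)$ is the quotient of a connected union of toric varieties by a free action of $\ker(\GL_g(\ZZ)\to\GL_g(\ZZ/n))$, which acts on the character group $\ZZ^g$ in the standard way. The monodromy is therefore the image of this group in $\GL_g(\FF_p)$. It contains ${\rm SL}_g(\FF_p)\neq1$, a contradiction.
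\end{proof}

\subsection{Other ground fields}
\begin{proof}[Proof of Theorem~\ref{thm:limits}\,\textup{(ii)}]
Let $q\colon\tX\to\A_g^*\otimes K$ be a smooth toroidal compactification with a level structure. By a theorem of Kimura \cite[Thm.\ 2.3]{Km}, pull-back along a proper surjection is injective on rational bivariant Chow rings, and its image consists of the classes whose two pull-backs to the fibre square agree. So we must show that $f_1^*\lambda_i=f_2^*\lambda_i$ whenever $f_1,f_2\colon Y\to\tX$ are maps from a normal variety with $qf_1=qf_2$. We may replace $Y$ by a finite normal cover.

After such a replacement the generic fibres of $\cB_{f_1}$ and $\cB_{f_2}$, defined as before, are isomorphic. Hence $\cB_{f_1}\cong\cB_{f_2}$ by \cite[I.2.7]{FC}. Now $f_j^*\EE^\vee$ is an extension of $\Lie\cB_{f_j}$ by $\Lie\cT_{f_j}$, and the latter becomes trivial on a finite \'etale cover. So $f_1^*\EE$ and $f_2^*\EE$ have the same rational Chern classes. The ring generated by the $\lambda_i$ on $\tX$, which is $\check\R_g$ by \cite{vdG,EV}, therefore lies in the image of $q^*$.
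\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limits}\,\textup{(iii)}]
For $g\ge7$, degree $6$ is in the stable range. By \cite{CL,ChL} and \cite[Thm.\ 5.1]{Lo}, the mixed Hodge structure $H^6(\A_g^*(\CC),\QQ)$ is then the direct sum of $\QQ\lambda_1^3$ and a nonsplit extension of $\QQ(-3)$ by $\QQ(0)$. Its rational classes in $F^3$ are thus the multiples of $\lambda_1^3$. The class $\ch_3$ of an algebraic vector bundle is rational and lies in $F^3$. But $\ch_3\EE$ and $\lambda_1^3$ are linearly independent in the stable cohomology of $\A_g(\CC)$.
\end{proof}

\begin{remark}
Parts (i) and (iii) have a common source. Over a cusp the Hodge bundle is flat, with monodromy in $\GL_g(\ZZ)$, and this prevents it from descending. Over $\CC$ the secondary classes of that flat bundle produce the Tate extensions of \cite{Lo}. In characteristic $p$ the monodromy factors through the finite group $\GL_g(\FF_p)$, which appears in Lemma~\ref{lem:acyclic} by way of Lang's theorem. It still obstructs the descent of the zip, but not that of its rational class in $K$-theory.
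\end{remark}

\end{document}
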